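\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Entire Grauert Tubes Are Oka Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every entire Grauert tube of a closed Riemannian manifold is elliptic in the sense of Gromov, and hence is an Oka manifold. No symmetry, periodicity or algebraicity is assumed. The main step is to extend the geodesic flow to a holomorphic action of $\bC$ on the whole holomorphic cotangent bundle of the tube. We also prove that this cotangent bundle has the symplectic density property.
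\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge1$, and let $T^rM$ be the set of tangent vectors of length less than $r$. A complex structure on $T^rM$ is \emph{adapted} if, for each geodesic $\gamma$, the map $\sigma+i\tau\mapsto\tau\gamma'(\sigma)$ is holomorphic wherever its values lie in $T^rM$. With such a structure, $T^rM$ is the \emph{Grauert tube} of radius $r$ and center $M$ \cite{GS91,LS91}. The tube is \emph{entire} if $r=\infty$.

The entire tube of the round sphere is the affine quadric. Further examples come from the other compact symmetric spaces \cite{PW91,Sz91} and from Aguilar's quotient construction \cite{A01}. The tubes of these symmetric spaces and of biquotients are quotients of complex Lie groups, and the group supplies them with many holomorphic maps from $\bC^k$. More precisely, they are \emph{Oka manifolds}: a holomorphic map into one of them from a neighborhood of a compact convex set $K\subset\bC^k$ is a uniform limit on $K$ of holomorphic maps defined on $\bC^k$. Our reference for Oka theory is \cite{F17}.

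The definition of an entire tube involves no group. It provides just one entire curve through each point outside the center.

\paragraph{Main Question.}
Is every entire Grauert tube an Oka manifold?

\smallskip
There are three reasons to ask this.
\begin{enumerate}
\item \textbf{Stein manifolds and their centers.}
Burns and Hind \cite{BH01} proved that a biholomorphism between tubes of the same finite radius comes from an isometry of the centers. This fails at infinite radius. The Main Question asks whether the opposite behavior always holds there, so that holomorphic maps from Stein manifolds into the tube meet only topological obstructions.

\item \textbf{Classification of entire tubes.}
It is natural to ask which properties of quotients of Lie groups follow from the existence of an entire tube alone. For the center, two such properties are nonnegative curvature \cite{LS91} and, in the simply connected case, rational ellipticity \cite{C21}. The Main Question is the corresponding problem for the complex manifold.

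\item \textbf{Good complexifications.}
Burns \cite{B82} conjectured that entire tubes are affine varieties, which relates them to Totaro's good complexifications \cite{T03}. An affine variety can be Kobayashi hyperbolic, so the Oka property is a restriction that affineness does not imply.
\end{enumerate}

Outside the group constructions, an affirmative answer is available in the cases where the tube has been identified with a standard one. This has been done for Zoll manifolds of type $S^n$ and $\mathbb{RP}^n$ \cite{BL18}, of type $\mathbb{CP}^n$ \cite{LS26} and of type $\mathbb{HP}^2$ \cite{S25}, and for Blaschke manifolds \cite{S26b}. For a general entire tube, Song \cite{S26a} proved that the complement of a hypersurface is affine and that $g$ extends meromorphically. As explained there, the extension can have poles. In that case the tube is not a holomorphic Riemannian manifold, and the usual exponential map is unavailable.

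We answer the Main Question in full. A \emph{spray} on a complex manifold $X$ is a holomorphic map $S\colon\cE\to X$ from the total space of a holomorphic vector bundle over $X$, with $S(0_z)=z$. It is \emph{dominating at $z$} if $S|_{\cE_z}$ is a submersion at $0_z$. The manifold is \emph{elliptic} if some spray is dominating at every point. Elliptic manifolds are Oka by Gromov's theorem \cite{G89}.

\begin{thm}\label{main}
Every entire Grauert tube of a closed connected Riemannian manifold is elliptic. A Grauert tube $T^rM$ is an Oka manifold if and only if $r=\infty$.
\end{thm}

\begin{cor}\label{cor:maps}
Let $X$ be an entire Grauert tube with center $M^n$.
\begin{enumerate}[label=\textbf{(\roman*)}]
\item Every continuous map from a Stein manifold to $X$ is homotopic to a holomorphic map.
\item There is a surjective holomorphic map $\bC^n\to X$.
\item If $X'$ is an entire Grauert tube with center $M'$, then every smooth map $M'\to M$ is a $C^\infty$ limit of restrictions of holomorphic maps $X'\to X$.
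\end{enumerate}
\end{cor}

The role of the missing group is played by the geodesic flow, regarded as a flow on covectors. Write $T^*X$ for the holomorphic cotangent bundle. It contains $T^*M$ as a totally real submanifold.

\begin{thm}\label{thm:flow}
Let $X$ be the entire Grauert tube of $(M,g)$. The function $\frac12\|\xi\|^2$ on $T^*M$ extends to a holomorphic, fiberwise quadratic function $H$ on $T^*X$, and the Hamiltonian vector field of $H$ is complete in complex time. Thus the geodesic flow extends to a holomorphic action $(G_\zeta)_{\zeta\in\bC}$ on all of $T^*X$.
\end{thm}

The proof of Theorem~\ref{main} has three steps.
\begin{enumerate}
\item Extend the inverse metric to $X$, and lift the complexified real geodesics to entire trajectories in $T^*X$.
\item Deduce that all trajectories are entire, because the real initial conditions form a non-pluripolar set.
\item Define a spray by flowing for time $-i$, changing the covector, and flowing back for time $i$. Strict plurisubharmonicity of $\|v\|^2$ gives domination, even at the poles of the metric.
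\end{enumerate}

The same flow produces many automorphisms. A Stein symplectic manifold has the \emph{symplectic density property} if the complete holomorphic symplectic vector fields generate a dense subalgebra of the Lie algebra of all holomorphic symplectic vector fields \cite{AH23}.

\begin{thm}\label{thm:density}
Let $X$ be an entire Grauert tube. Under the Poisson bracket, $H$ and $\cO(X)$ generate a dense Lie subalgebra of $\cO(T^*X)$. Consequently $T^*X$ has the symplectic density property, and its holomorphic symplectic automorphisms act $k$-transitively for every $k$.
\end{thm}

Earlier examples with this property or its Hamiltonian version include $\bC^{2n}$ \cite{F96}, closed coadjoint orbits \cite{DW22}, Calogero--Moser spaces \cite{AH23} and $(\bC^*)^{2n}$ \cite{AH25}.

Several of our tools come from earlier work. Hall and Kirwin \cite{HK11} described the adapted structure by the geodesic flow at time $i$. The extension of the inverse metric is a form of Song's extension theorem \cite{S26a}, of which we give a direct proof. Aslam, Burns and Irvine \cite{ABI17} used the completeness of complexified \emph{real} geodesics to study left-invariant metrics. The use of plurisubharmonic functions to prove completeness of holomorphic vector fields goes back to \cite{F96,AFR00}. We do not address Burns' conjecture or the remaining Zoll cases, and we do not know whether $X$ itself is always holomorphically homogeneous.

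\section{Structure of the Cotangent Bundle}

From now on $X=(TM,J)$ is an entire Grauert tube, and $M\subset X$ is the zero section.

\subsection{Results of Lempert--Sz\H{o}ke and Lempert}

For $v\in TM$, let $\gamma_v$ be the geodesic with $\gamma_v'(0)=v$. By assumption
\[
   \phi_v\colon\bC\to X,\qquad \phi_v(\sigma+i\tau)=\tau\gamma_v'(\sigma),
\]
is holomorphic. It equals $\gamma_v$ on $\bR$, and $\phi_v(i)=v$. Put $E(v)=\frac12\|v\|^2$. We need only the following two facts about Grauert tubes.

\begin{prop}\label{prop:known}
\leavevmode
\begin{enumerate}[label=\textbf{(\roman*)}]
\item \textup{\cite{LS91}} The function $E$ is a strictly plurisubharmonic exhaustion of $X$. In particular $X$ is Stein and $M$ is totally real. On a tube of finite radius, $E$ is also strictly plurisubharmonic.
\item \textup{\cite{L93}} The submanifold $M\subset X$ and the metric $g$ are real-analytic.
\end{enumerate}
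\end{prop}

\subsection{The local holomorphic geodesic flow}

Let $\pi\colon T^*X\to X$ be the projection. The manifold $T^*X$ is Stein, being a vector bundle over a Stein manifold. In canonical coordinates $(z,p)$, its Liouville form and Poisson bracket are
\[
   \theta=\sum_j p_j\,dz_j,\qquad
   \{F,K\}=\sum_j\Bigl(\frac{\partial F}{\partial p_j}\frac{\partial K}{\partial z_j}
   -\frac{\partial F}{\partial z_j}\frac{\partial K}{\partial p_j}\Bigr).
\]
The Hamiltonian vector field of $F$ is $V_F=\{F,\cdot\}$.

For $x\in M$ we have $T_x^*X=T_x^*M\otimes\bC$. This makes $T^*M$ a real-analytic totally real submanifold of $T^*X$ of maximal dimension. We write $v^\flat=g(v,\cdot)$. Thus $v\in T_xM$ is a point of $X$, while $v^\flat$ is a point of $T^*X$ lying over $x$. The pullback of $\theta$ by $v\mapsto v^\flat$ is the real Liouville form $\theta_M$ of $TM$.

By Proposition~\ref{prop:known}(ii), the inverse metric extends holomorphically to $X_\varepsilon=T^\varepsilon M$ for some $\varepsilon>0$. This gives a holomorphic, fiberwise quadratic function $H$ on $T^*X_\varepsilon$ with $H(v^\flat)=E(v)$. Let $G_\zeta$ be the local holomorphic flow of $V_H$. For real $\sigma$ we have $G_\sigma(v^\flat)=\gamma_v'(\sigma)^\flat$.

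Since $H$ is quadratic, $\theta(V_H)=2H$. Also $\iota_{V_H}d\theta=-dH$, so $\mathcal L_{V_H}\theta=dH$. Hence, wherever the flow is defined,
\begin{equation}\label{eq:flow}
   G_\zeta^*\theta=\theta+\zeta\,dH,\qquad
   G_\zeta(\lambda\xi)=\lambda\,G_{\lambda\zeta}(\xi).
\end{equation}
The second identity expresses the homogeneity of Hamilton's equations.

\subsection{An extension lemma}

We use the following variant of Hartogs' classical theorem twice.

\begin{lem}\label{lem:hartogs}
Let $Y$ be a connected complex manifold of dimension $m$, and let $Y_0\subset Y$ be a nonempty real-analytic totally real submanifold of real dimension $m$. Let $F$ be a holomorphic map from a neighborhood of $Y\times\{0\}$ in $Y\times\bC$ to a Stein manifold $Z$. Suppose that, for each $y\in Y_0$, the germ of $F(y,\cdot)$ at $0$ extends to a holomorphic map $\bC\to Z$. Then there is a holomorphic map $Y\times\bC\to Z$ that agrees with $F$ near $Y\times\{0\}$.
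\end{lem}

\begin{proof}
Embed $Z$ as a closed submanifold of $\bC^N$. It suffices to extend the components of $F$, since the equations of $Z$ then continue to hold by the identity theorem. So let $Z=\bC$ and write $F=\sum_k c_k(y)\zeta^k$ with $c_k\in\cO(Y)$. For the indices $k\ge1$ with $c_k\not\equiv0$, put
\[
   w_k=\tfrac1k\log|c_k|.
\]
These functions are plurisubharmonic. They are locally uniformly bounded above by the Cauchy estimates, and $w_k\to-\infty$ pointwise on $Y_0$.

Choose a chart containing the closed unit polydisc in which $Y_0$ is $\bR^m$. Let $\Delta^+$ be the open upper half-disc. For $y\in(\Delta^+)^m$, let $\nu_y$ be the product of the harmonic measures of $\Delta^+$ at $y_1,\dots,y_m$. Subharmonicity in each variable gives
\[
   w_k(y)\le\int w_k\,d\nu_y.
\]
Since $\nu_y([-1,1]^m)>0$, Fatou's lemma shows that $w_k(y)\to-\infty$. This holds on an open set, so no subsequence of $(w_k)$ converges in $L^1_{\mathrm{loc}}(Y)$.

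A sequence of plurisubharmonic functions on a connected manifold that is locally uniformly bounded above either has such a subsequence or tends to $-\infty$ locally uniformly \cite[Theorem~3.2.12]{H94}. The second alternative therefore holds, and the series converges locally uniformly on $Y\times\bC$.
\end{proof}

\section{Observations on the Geodesic Flow}

The link between the tube and its cotangent bundle is the $(1,0)$-form
\[
   s:=2i\,\partial E,
\]
which we regard as a smooth section $s\colon X\to T^*X$.

\subsection{The graph of \texorpdfstring{$s$}{s}}

\begin{lem}\label{lem:graph}
\leavevmode
\begin{enumerate}[label=\textbf{(\arabic*)}]
\item The function $E$ is real-analytic on $X$, and $s(X)$ is a real-analytic totally real submanifold of $T^*X$ of maximal dimension.
\item For all sufficiently short vectors $v$, we have $G_i(v^\flat)=s(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
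(1) The analyticity of $E$ is known \cite{L93}, but it also follows quickly from Lemma~\ref{lem:hartogs}. The holomorphic curves $\zeta\mapsto\pi G_\zeta(v^\flat)$ and $\phi_v$ agree for real $\zeta$, so they have the same germ at $0$. Apply the lemma with $Y=T^*X_\varepsilon$, $Y_0=T^*M$ and $Z=X$. We obtain a holomorphic map $e\colon T^*X_\varepsilon\times\bC\to X$ with $e(v^\flat,\zeta)=\phi_v(\zeta)$.

The diffeomorphism $T^*M\to X$, $v^\flat\mapsto v$, is the restriction of $e(\cdot,i)$. It is therefore real-analytic, and so is its inverse. Since $\frac12\|\xi\|^2$ is real-analytic on $T^*M$, the function $E$ is real-analytic on $X$.

In coordinates, $s(X)$ is the graph $p_j=2i\,\partial E/\partial z_j$. It has real dimension $2n$. It is totally real because the matrix $(\partial^2E/\partial z_j\partial\bar z_k)$ is invertible.

(2) By homogeneity and the compactness of $M$, the point $G_\zeta(v^\flat)$ is defined for $|\zeta|<2$ when $v$ is short. Moreover $\pi G_i(v^\flat)=\phi_v(i)=v$. Thus $\alpha(v):=G_i(v^\flat)$ is a smooth section of $T^*X$ near $M$, that is, a $(1,0)$-form. The tautological property of $\theta$ and \eqref{eq:flow} give
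\begin{equation}\label{eq:alpha}
   \alpha=\alpha^*\theta=\theta_M+i\,dE.
\end{equation}
A $(1,0)$-form is determined by its imaginary part, and $\im(2i\,\partial E)=dE$. Hence $\alpha=s$.
\end{proof}

\subsection{The Hamiltonian is entire}

\begin{prop}\label{prop:H}
There is a holomorphic section $a$ of $\Sym^2TX$ such that $\frac12a(\xi,\xi)=H(\xi)$ on $T^*X_\varepsilon$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:graph}(1), the function $s(z)\mapsto E(z)$ on $s(X)$ extends to a holomorphic function $\widetilde H$ on a neighborhood $W$ of $s(X)$. Using a Hermitian metric and a positive continuous function $\delta$ on $X$, we may take
\[
   W=\{\xi\in T^*X : |\xi-s(\pi\xi)|<\delta(\pi\xi)\}.
\]
Then $W$ is connected and meets each fiber in a nonempty convex set.

For short $v$, Lemma~\ref{lem:graph}(2) and conservation of energy give $H(s(v))=H(v^\flat)=E(v)$. So $H$ and $\widetilde H$ agree on an open piece of $s(X)$, and hence on an open subset of $W$. On that subset, all third derivatives of $\widetilde H$ along the fibers vanish and
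\[
   \sum_jp_j\frac{\partial\widetilde H}{\partial p_j}=2\widetilde H.
\]
Both statements are independent of coordinates, so they hold on all of $W$ by the identity theorem. Thus $\widetilde H$ is the restriction of a quadratic form on each fiber. Its fiberwise Hessian is the required tensor $a$.
\end{proof}

From now on $H=\frac12a(\xi,\xi)$ denotes the function on all of $T^*X$.

\subsection{The flow is complete}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
\leavevmode

\smallskip
\noindent\textbf{Step 1. Real initial conditions.}
Fix $v\in TM$ and define $c_v\colon\bC\to T^*X$ by
\[
   c_v(\sigma+i\tau)=
   \begin{cases}
      \tau^{-1}\,s\bigl(\phi_v(\sigma+i\tau)\bigr),&\tau\ne0,\\
      \gamma_v'(\sigma)^\flat,&\tau=0.
   \end{cases}
\]
Put $w=\gamma_v'(\sigma)$. For small $\tau\neq0$, Lemma~\ref{lem:graph}(2) and \eqref{eq:flow} give
\[
   c_v(\sigma+i\tau)=\tau^{-1}s(\tau w)=\tau^{-1}G_i(\tau w^\flat)=G_{i\tau}(w^\flat).
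\]
Thus $c_v$ is a holomorphic integral curve of $V_H$ on a strip around $\bR$. On each open half-plane $c_v$ is real-analytic, because $s$ is real-analytic and $\phi_v$ is holomorphic. The equations $\bar\partial c_v=0$ and $c_v'=V_H\circ c_v$ therefore hold on all of $\bC$. Hence the integral curve through each point of $T^*M$ is entire.

\smallskip
\noindent\textbf{Step 2. Arbitrary initial conditions.}
The local flow of $V_H$ is a holomorphic map from a neighborhood of $T^*X\times\{0\}$ to the Stein manifold $T^*X$. By Step~1, Lemma~\ref{lem:hartogs} applies with $Y=Z=T^*X$ and $Y_0=T^*M$. We obtain a holomorphic map $(\xi,\zeta)\mapsto G_\zeta(\xi)$ on $T^*X\times\bC$. It satisfies $\partial_\zeta G_\zeta=V_H\circ G_\zeta$ by the identity theorem, so it is the flow of $V_H$.
\end{proof}

Evaluating $c_v$ at $i$, we now have
\begin{equation}\label{eq:Gi}
   G_i(v^\flat)=s(v),\qquad \pi G_i(v^\flat)=v\qquad\text{for every }v\in TM.
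\end{equation}

\subsection{No conjugate points at time \texorpdfstring{$i$}{i}}

\begin{lem}\label{lem:nonconj}
For every $x\in M$ and $v\in T_xM$, the holomorphic map $\pi\circ G_i\colon T_x^*X\to X$ has invertible differential at $v^\flat$.
\end{lem}

\begin{proof}
By \eqref{eq:Gi}, the computation \eqref{eq:alpha} holds on all of $X$. Thus $s=\theta_M+i\,dE$, and
\[
   -2i\,\partial\bar\partial E=ds=d\theta_M.
\]
The form $\theta_M$ vanishes on the fiber $T_xM\subset X$. This fiber is therefore Lagrangian for the K\"ahler form $i\partial\bar\partial E$, and in particular it is totally real.

By \eqref{eq:Gi} again, $\pi\circ G_i$ maps the real subspace $T_x^*M$ diffeomorphically onto $T_xM$. The image of its differential at $v^\flat$ is thus a complex subspace of $T_vX$ containing a totally real subspace of real dimension $n$. It is all of $T_vX$.
\end{proof}

\section{Main Result: \texorpdfstring{$X$}{X} is Elliptic}

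Theorem~\ref{thm:flow} already provides a spray, namely $\pi\circ G_1\colon T^*X\to X$. Its fiber derivative at $0_z$ is $a(z)$, so it is not dominating at the poles of the metric. We therefore base the spray at a nonzero covector.

\begin{proof}[Proof of Theorem~\ref{main}]
\leavevmode

\smallskip
\noindent\textbf{Step 1. A spray for each holomorphic $1$-form.}
Let $\alpha$ be a holomorphic section of $T^*X$. Put
\[
   \beta=G_{-i}\circ\alpha\colon X\to T^*X,\qquad
   f=\pi\circ\beta\colon X\to X,\qquad
   \cE_\alpha=f^*T^*X.
\]
For $\eta\in(\cE_\alpha)_z=T^*_{f(z)}X$, define
\[
   S_\alpha(z,\eta)=\pi G_i\bigl(\beta(z)+\eta\bigr).
\]
By Theorem~\ref{thm:flow}, this map is holomorphic on the whole total space of $\cE_\alpha$. Since $S_\alpha(z,0)=\pi\alpha(z)=z$, it is a spray. The set where it is not dominating is the zero set of the determinant of a holomorphic bundle map $\cE_\alpha\to TX$, and so is a closed analytic subset of $X$.

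Suppose that $\alpha(v)=s(v)$ at some point $v\in X$. Then $\beta(v)=v^\flat$ by \eqref{eq:Gi}, and Lemma~\ref{lem:nonconj} says that $S_\alpha$ is dominating at $v$.

\smallskip
\noindent\textbf{Step 2. Finitely many forms suffice.}
We choose $\alpha_0,\dots,\alpha_n$ inductively. Let $Z_j$ be the analytic set on which none of $S_{\alpha_0},\dots,S_{\alpha_j}$ is dominating, with $Z_{-1}=X$.

Pick one point on each irreducible component of $Z_{j-1}$. The components form a locally finite family, so these points form a closed discrete set. By Cartan's Theorem~B, there is a holomorphic $1$-form $\alpha_j$ that equals $s$ at all of them. By Step~1, $Z_j$ contains no irreducible component of $Z_{j-1}$. The dimension thus drops at each stage until the set is empty, and $Z_n=\varnothing$.

\smallskip
\noindent\textbf{Step 3. Composition.}
Since $X$ is Stein, each $\cE_{\alpha_j}$ is a quotient of a trivial bundle $X\times\bC^{N_j}$. Composing with the quotient map gives a spray $S_j\colon X\times\bC^{N_j}\to X$ that is dominating at the same points as $S_{\alpha_j}$. Define
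\[
   S(z,t_0,\dots,t_n)=S_n\bigl(\cdots S_1(S_0(z,t_0),t_1)\cdots,t_n\bigr).
\]
This is a spray. At $t=0$, its derivative in $t_j$ is that of $S_j(z,\cdot)$. By Step~2 it is dominating everywhere. Hence $X$ is elliptic, and therefore Oka.

\smallskip
\noindent\textbf{Step 4. Finite radius.}
Let $r<\infty$ and let $c\colon\bC\to T^rM$ be holomorphic. The subharmonic function $E\circ c$ is bounded, hence constant. As $E$ is strictly plurisubharmonic, $c$ is constant. An Oka manifold of positive dimension contains nonconstant entire curves, so $T^rM$ is not Oka.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
We use the Oka principle \cite[Theorem~5.4.4]{F17}. It says that a continuous map from a Stein manifold $Y$ to an Oka manifold is homotopic to a holomorphic map. If the given map is holomorphic near a compact $\cO(Y)$-convex set, then the holomorphic map can be chosen to approximate it on that set. This proves (i). Every connected Oka manifold of dimension $n$ is a holomorphic image of $\bC^n$ \cite{F17b}, which proves (ii).

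For (iii), first approximate the given map by a real-analytic one. That map extends to a holomorphic map $T^{3\delta}M'\to X$ for some $\delta>0$. Compose it with the radial retraction of $X'$ onto $\{\|v\|\le2\delta\}$. The result is continuous on $X'$ and holomorphic near $\{\|v\|\le\delta\}$. This set is $\cO(X')$-convex, being a sublevel set of a plurisubharmonic exhaustion. The Oka principle gives uniform approximation on it, and the Cauchy estimates give $C^\infty$ approximation on $M'$.
\end{proof}

\section{The Density Property of \texorpdfstring{$T^*X$}{T*X}}

We identify a holomorphic section of $\Sym^kTY$ with a function on $T^*Y$ that is homogeneous of degree $k$ on the fibers. For a vector field $\eta$, the operator $\{\eta,\cdot\}$ is then the Lie derivative.

The following criterion uses the idea of Kaliman and Kutzschebauch \cite{KK08} of finding a module inside a Lie algebra. For related results in real geometry, see \cite{BT22} on shears and \cite{KMP26} on gradient vector fields.

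\begin{prop}\label{prop:generation}
Let $Y$ be a connected Stein manifold of dimension $n\ge1$, let $(a_j)$ be a family of holomorphic sections of $\Sym^2TY$, and put $H_j=\frac12a_j(\xi,\xi)$. Let $\fg\subset\cO(T^*Y)$ be the closure of the Lie algebra generated by $\cO(Y)$ and the $H_j$. Suppose that
\begin{enumerate}[label=\textbf{(\roman*)}]
\item the vector fields in $\fg$ span $T_zY$ for every $z\in Y$;
\item for some $z_0\in Y$, the images of the maps $a_j\colon T^*_{z_0}Y\to T_{z_0}Y$ span $T_{z_0}Y$.
\end{enumerate}
Then $\fg=\cO(T^*Y)$.
\end{prop}

\begin{proof}
Let $\fg_k=\fg\cap H^0(Y,\Sym^kTY)$ and
\[
   \fm_k=\{F\in\fg_k : hF\in\fg\text{ for all }h\in\cO(Y)\}.
\]
This is a closed $\cO(Y)$-module. It is stable under $\{\eta,\cdot\}$ for $\eta\in\fg_1$, because $h\{\eta,F\}=\{\eta,hF\}-(\eta h)F$.

If $\fm_k$ spans every fiber of $\Sym^kTY$, then it contains every section. Indeed, finitely many of its elements span the fibers over a given relatively compact Stein Runge domain. There, any section is a combination of them by Cartan's Theorem~B, and the coefficients can be approximated by elements of $\cO(Y)$. The fiberwise Taylor series of a holomorphic function on $T^*Y$ converges locally uniformly. It therefore suffices to show that each $\fm_k$ spans every fiber.

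Fix $j$ and $f\in\cO(Y)$, and put
\[
   \varphi=\{H_j,f\}=a_j(df,\cdot),\qquad b=\{\varphi,f\}=a_j(df,df).
\]
For $F,K\in\cO(T^*Y)$ and $t\in\bC$, the Leibniz rule gives
\begin{equation}\label{eq:symbol}
   \{e^{-tf}F,\,e^{tf}K\}=\{F,K\}+t\{FK,f\}.
\end{equation}
We also use that a polynomial in $t$ with values in $\fg$ has its coefficients in $\fg$. Below, $h\in\cO(Y)$ is arbitrary.

\smallskip
\noindent\textbf{Step 1. Degree one at a general point.}
The algebra $\fg$ contains
\[
   \{H_j,e^{-tf}\}=e^{-tf}(-t\varphi),\qquad
   \{H_j,he^{tf}\}=e^{tf}\bigl(th\varphi+\{H_j,h\}\bigr).
\]
By \eqref{eq:symbol}, their bracket is a polynomial in $t$ whose $t^3$-coefficient is $-2hb\varphi$. Hence $b\varphi\in\fm_1$.

If $a_j(z_0)\ne0$, the covectors $q$ at $z_0$ with $a_j(q,q)\neq0$ are dense. So the vectors $a_j(q,q)\,a_j(q,\cdot)$ span the image of $a_j(z_0)$. Varying $f$ and $j$ and using (ii), we see that $\fm_1$ spans $T_{z_0}Y$.

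\smallskip
\noindent\textbf{Step 2. Degree one at every point.}
Fix $z\in Y$ and a holomorphic volume form $\nu$ near $z$. Let $I\subset\cO_{Y,z}$ be the ideal generated by the functions $\nu(\eta_1,\dots,\eta_n)$ with all $\eta_l\in\fm_1$. By Step~1 and the identity theorem, $I\ne0$. For $\eta\in\fg_1$,
\[
   \eta\bigl(\nu(\eta_1,\dots,\eta_n)\bigr)
   =(\operatorname{div}_\nu\eta)\,\nu(\eta_1,\dots,\eta_n)
   +\sum_l\nu(\eta_1,\dots,[\eta,\eta_l],\dots,\eta_n),
\]
so $\eta I\subset I$. Take a nonzero element of $I$ with the least vanishing order at $z$. If that order were positive, then by (i) some $\eta\in\fg_1$ would lower it. Thus $I$ contains a unit, and $\fm_1$ spans $T_zY$. It follows that $\fg$ contains all holomorphic vector fields on $Y$.

\smallskip
\noindent\textbf{Step 3. Higher degrees.}
By Step~2, $\fg$ contains $e^{-tf}\varphi$ and
\[
   \{H_j,e^{tf}h\varphi\}=e^{tf}\bigl(th\varphi^2+\{H_j,h\varphi\}\bigr).
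\]
The $t^2$-coefficient of their bracket is $3hb\varphi^2$. Hence $b\varphi^2\in\fm_2$. Suppose that $b^{2k-3}\varphi^k\in\fm_k$ for some $k\ge2$. The $t$-coefficient of
\[
   \{e^{-tf}b^{2k-3}\varphi^k,\;e^{tf}hb\varphi^2\}
\]
is $(k+2)hb^{2k-1}\varphi^{k+1}$. By induction, $b^{2k-3}\varphi^k\in\fm_k$ for all $k\ge2$. Choosing $j$ and $f$ with $b\not\equiv0$ gives $\fm_k\ne0$.

The space $\fm_k$ is stable under the Lie derivatives along all holomorphic vector fields. Lowering the vanishing order as in Step~2, we find that its space of values at any point $z$ is nonzero. Vector fields vanishing at $z$ can have any linear part, so this space of values is invariant under $\mathfrak{gl}(T_zY)$. Since $\Sym^kT_zY$ is irreducible, $\fm_k$ spans it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We apply Proposition~\ref{prop:generation} to $Y=X$ and the single function $H$. Condition (ii) holds at each point of $M$.

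\smallskip
\noindent\textbf{Step 1. Condition (i).}
The Hamiltonian flow of $h\in\cO(X)$ is the translation $\xi\mapsto\xi-t\,dh$. Together with Theorem~\ref{thm:flow}, this shows that each generator $K$ of $\fg$ has a complete flow $\Phi_t$. For $F\in\fg$, the Taylor series
\[
   F\circ\Phi_t=\sum_k\frac{t^k}{k!}\,V_K^kF
\]
converges in $\cO(T^*X)$, so $F\circ\Phi_t\in\fg$. Also, $\fg$ contains the homogeneous components of its elements, because the generators are homogeneous and the projection onto each degree is continuous.

Let $v\in X$, and let $q\in T_v^*X$ annihilate the values of $\fg_1$ at $v$. Regard $q$ as a constant vector field on the fiber $T^*_vX$. For $F\in\fg$, the derivative $dF(q)$ at the origin of this fiber depends only on the component of $F$ of degree one, and hence vanishes. By invariance under translations, $dF(q)=0$ at every point of the fiber.

Apply this at the point $s(v)$ to $F=h\circ\pi\circ G_{-i}$, for all $h\in\cO(X)$. By \eqref{eq:Gi}, we find that $\eta:=dG_{-i}(q)$ is a vertical tangent vector at $v^\flat$. Since
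\[
   d(\pi\circ G_i)(\eta)=d\pi(q)=0,
\]
Lemma~\ref{lem:nonconj} gives $\eta=0$, and so $q=0$. Thus (i) holds and $\fg=\cO(T^*X)$.

\smallskip
\noindent\textbf{Step 2. Symplectic vector fields.}
These correspond to closed holomorphic $1$-forms on $T^*X$. By radial integration along the fibers, each such form is $dF+\pi^*\beta$, where $F\in\cO(T^*X)$ and $\beta$ is a closed holomorphic $1$-form on $X$. The field corresponding to $\pi^*\beta$ generates fiberwise translations and is complete. By Step~1, $V_F$ is a limit of Lie combinations of complete Hamiltonian fields. This proves the symplectic density property.

\smallskip
\noindent\textbf{Step 3. Transitivity.}
Let $\Gamma$ be the group generated by the flows of the generators of $\fg$. Consider the functions $K\circ\psi$, with $K$ a generator and $\psi\in\Gamma$. Their Hamiltonian flows lie in $\Gamma$. Their closed linear span is $\Gamma$-invariant, hence stable under brackets with the generators. It therefore equals $\cO(T^*X)$.

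Since $T^*X$ is Stein, the Hamiltonian fields of these functions span each tangent space of the manifold of ordered $k$-tuples of distinct points of $T^*X$. All $\Gamma$-orbits in this connected manifold are thus open, and there is only one.
\end{proof}

\begin{rem}
Proposition~\ref{prop:generation} also applies to a connected Stein manifold $Y$ whose complete vector fields $\eta_j$ span every tangent space, for instance one with the density property. Take $H_j=\frac12\eta_j^2$. Its flow is the cotangent lift of the flow of $\eta_j$, run at constant speed on each orbit, and so is complete. Conditions (i) and (ii) hold because $\{H_j,f\}=(\eta_jf)\eta_j$. Hence $T^*Y$ has the symplectic density property, as asked in \cite[Problem~2.15]{FK22}. For an entire tube, Theorem~\ref{thm:flow} replaces the assumption on complete vector fields.
\end{rem}

\end{document}
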